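\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{{\intercal}}
\DeclareMathOperator{\conv}{conv}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{defn}{Definition}

\title{Polynomial Bounds on the Chv\'atal Rank\\ via Augmentation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Chv\'atal rank of a polyhedron is the number of rounds of Chv\'atal--Gomory cuts needed to reach its integer hull. We prove that every rational polyhedron in $\R^n$ without integer points has rank $O(n^4\log^7 n)$. The previous bound, due to Cook, Coullard and Tur\'an (1987), was $n^{O(n)}$.

For polyhedra that do contain integer points we obtain two more polynomial bounds. The rank is at most $\mathrm{poly}(n)\cdot\Delta$ if the constraint matrix has subdeterminants bounded by $\Delta$, and at most $\mathrm{poly}(n)\cdot k$ for polytopes in $[0,k]^n$. The dependence on $\Delta$ and $k$ is optimal. For polytopes in the $0/1$ cube we lower the bound of Eisenbrand and Schulz from $O(n^2\log n)$ to $O(n^2)$, which matches the lower bound of Rothvoss and Sanit\`a.

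The main proof is an augmentation argument. We show that a point surviving many rounds of cuts can be augmented, in polynomially many steps, to an integer point.
\end{abstract}

\section{Introduction}

Cutting planes are a basic tool of integer programming, and the oldest general family is due to Gomory~\cite{Gomory} and Chv\'atal~\cite{Chvatal}. Consider a rational polyhedron
\begin{equation}\label{eq:P}
P=\{x\in\R^n: Ax\le b\},
\end{equation}
and let $P_I$ be the convex hull of its integer points. If $c\in\Z^n$ and $c^\T x\le\beta$ holds on $P$, then the \emph{cut} $c^\T x\le\lfloor\beta\rfloor$ holds on $P_I$. The points satisfying all cuts form the \emph{closure} $P'$. Put $P^{(0)}=P$ and $P^{(t+1)}=(P^{(t)})'$. The \emph{Chv\'atal rank} of $P$ is the least $t$ with $P^{(t)}=P_I$. It is always finite~\cite{Chvatal,Sch80}, and it measures the depth of the cutting-plane proofs needed to describe $P_I$.

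The triangle with vertices $(0,0)$, $(1,0)$ and $(\frac12,k)$ has rank at least $k$ (see~\cite[Chapter 23]{Sch86}), so the dimension alone does not bound the rank. Cook, Coullard and Tur\'an~\cite{CCT} found that it does when $P$ has no integer point. Their argument gives $n^{O(n)}$, while the standard examples have rank $n$~\cite{CCH}. To our knowledge the following question has been open since then: \emph{does every system without integer solutions have a cutting-plane refutation whose depth is polynomial in the number of variables?} Our main result says that it does, whatever the number of rows and the size of the coefficients.

\begin{thm}\label{thm:empty}
Every rational polyhedron in $\R^n$ without integer points has Chv\'atal rank $O(n^4\log^7 n)$.
\end{thm}

When $P$ has integer points a second parameter is needed. Two natural choices are the subdeterminants of $A$ and the range of the variables.

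\begin{thm}\label{thm:general}
Let $P$ be as in~\eqref{eq:P}, with $A$ and $b$ integral.
\begin{enumerate}[(i)]
\item If $A$ has rank $r\ge1$ and its $r\times r$ minors are at most $\Delta$ in absolute value, then $P$ has Chv\'atal rank $O(\Delta\, n^7\log^7 n)$.
\item If $P\subseteq[0,k]^n$ for a positive integer $k$, then $P$ has Chv\'atal rank $O(k\,n^6\log^7 n)$, and also $O(k^3n^4\log n)$.
\end{enumerate}
\end{thm}

The triangle above lies in $[0,k]^2$ and has $\Delta=4k$, so the linear dependence on $k$ and $\Delta$ cannot be improved. For $k=1$ we also determine the dependence on $n$.

\begin{thm}\label{thm:cube}
Every rational polytope in $[0,1]^n$ has Chv\'atal rank at most $32n^2+O(n\log n)$.
\end{thm}

Rothvoss and Sanit\`a~\cite{RS} constructed polytopes in $[0,1]^n$ of rank $\Omega(n^2)$. Hence the largest rank in the $0/1$ cube is $\Theta(n^2)$.

\smallskip
Our approach has parallels with a result about pivot rules. De Loera, Kafer and Sanit\`a~\cite{DKS} proved that steepest edges solve a linear program over a $0/1$ polytope in a strongly polynomial number of steps. Their key observation is that such a polytope, seen from a vertex, lies in an orthant, where the $1$-norm is linear. Together with the decomposition of a direction into circuits, this guarantees inverse polynomial progress in every augmentation. They then remove the dependence on the objective by exchanging it for a Diophantine approximation~\cite{FT}, which is used only in the analysis. We borrow this last idea in a different form. For cutting planes, the comparison raises two questions:
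\begin{itemize}
\item \emph{What is an augmentation, and which orthant should be used for an arbitrary polyhedron?}
\item \emph{Which approximations of an objective are useful for deriving cuts?}
\end{itemize}

\paragraph{Augmenting through the closures.}
Our augmentations travel outwards, from $P^{(t)}$ to $P^{(t-2)}$. They are supplied by the next lemma. It says that a point surviving two rounds can either be improved by a fixed amount, or be made integral in prescribed directions at no loss.

\begin{lem}\label{lem:step}
Let $Q\subseteq\R^n$ be a rational polyhedron, $x\in Q^{(2)}$, and $c,w_1,\dots,w_j\in\Z^n$. There is a point $y\in Q$ such that
\begin{enumerate}[(a)]
\item $d^\T(y-x)\ge\frac12$ for some $d\in\{c,\,c\pm w_1,\dots,c\pm w_j\}$, or
\item $c^\T(y-x)\ge0$, and $w_i^\T y\in\Z$ for all $i$.
\end{enumerate}
\end{lem}

We build the orthant during the walk. Whenever case (b) occurs, the flatness theorem yields one more affine function that is nonnegative on $P$ and small at the current point. Progress is measured by a concave perturbation of the $1$-norm of these functions. Each new function \emph{adds} a polynomial amount to this measure. In the induction of~\cite{CCT}, each flat direction \emph{multiplies} the bound by a polynomial.

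\paragraph{Approximating the objective function.}
To derive an inequality with a large normal vector $c$, one first derives inequalities for coarser versions of $c$. The cost of each refinement is governed by the $1$-norm of the rounding error. With binary digits this norm can be about $n$ at every scale. We show that a better choice of scales makes the total error independent of $c$.

\begin{lem}\label{lem:chain}
Let $c\in\Z^n\setminus\{0\}$. There are $J\le\log_3\|c\|_\infty+2$, integer vectors $c_0=c,c_1,\dots,c_J=0$, and reals $\mu_1,\dots,\mu_J>0$ such that the errors $e_j:=c_{j-1}-\mu_jc_j$ satisfy
\[
\sum_{j=1}^J\|e_j\|_1\le16n^2 .
\]
If $c$ is nonnegative, then so is every $c_j$.
\end{lem}

Theorem~\ref{thm:general} follows from this lemma, Theorem~\ref{thm:empty}, and a circuit decomposition. Theorem~\ref{thm:cube} combines the lemma with an induction over the faces of the cube.

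\subsection{Earlier work and how our results compare}

\paragraph{General polyhedra.}
The proof in~\cite{CCT} chooses a flat direction and removes the integer slices orthogonal to it one after another. It therefore remains exponential even with the nearly optimal flatness theorem of Reis and Rothvoss~\cite{RR}. Our proof gives a polynomial bound from any polynomial flatness theorem, for instance that of Kannan and Lov\'asz~\cite{KL}. Cook, Gerards, Schrijver and Tardos~\cite{CGST} showed that the rank of~\eqref{eq:P} is bounded independently of $b$. Their bound has the form $2^{\mathrm{poly}(n)}\Delta^{O(n)}$, where $\Delta$ ranges over minors of all orders. We reuse their proximity argument in Section~\ref{sec:general}. We know of no earlier bound that is polynomial in $n$ in either setting of Theorem~\ref{thm:general}, apart from special cases such as $k=1$.

\paragraph{The 0/1 cube.}
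Bockmayr, Eisenbrand, Hartmann and Schulz~\cite{BEHS} proved that polytopes in $[0,1]^n$ have rank $O(n^3\log n)$, and rank at most $n$ if they have no integer point. Eisenbrand and Schulz~\cite{ES} improved the first bound to $O(n^2\log n)$. Scaling the normal vector and inducting over faces are ideas from these two papers. Inductions in which the dimension and the integrality gap contribute additively appear in~\cite{ES,BFHW}. The new ingredient in Theorem~\ref{thm:cube} is Lemma~\ref{lem:chain}. The lower bound in~\cite{RS} uses vectors that are badly approximable on $\Omega(n)$ consecutive scales, and our proof shows that no vector is that badly approximable on more than $O(n)$ scales. It joins Dirichlet's pigeonhole argument with a count of subset sums like the one in a lemma of Goemans (see~\cite{Radzik}).

\paragraph{Augmentation and potentials.}
The paper~\cite{DKS} concerns linear programming and does not treat cutting planes. Its bound on circuit diameters has since been made strongly polynomial by Natura~\cite{Natura}. Its bound on monotone edge paths does not extend to larger boxes: Black~\cite{Black} found lattice polytopes in $[0,3]^n$ with exponential monotone diameter. Our augmentations need not follow edges, so this obstacle does not affect them. A strictly convex potential was used by Dillon and Varadarajan~\cite{DV} to count the convex layers of a grid, and our potential plays a similar role.

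\section{Preliminaries}\label{sec:prelim}

Asymptotic bounds are for $n\ge2$, and all hidden constants are absolute. We use the following facts about a rational polyhedron $P$; see~\cite[Chapters 16 and 23]{Sch86}. The sets $P'$ and $P_I$ are rational polyhedra. If $P_I\neq\emptyset$, then $P_I$ and $P$ have the same recession cone. For every face $F$ of $P$ and every $t$,
\begin{equation}\label{eq:face}
F^{(t)}=P^{(t)}\cap F .
\end{equation}

The \emph{width} of a set $G$ along $w$ is $\sup_{x,y\in G}w^\T(x-y)$.

\begin{prop}[Flatness theorem~\cite{RR}]\label{prop:flat}
There are numbers $1\le\omega_n=O(n\log^3n)$ such that every convex body in $\R^m$, $1\le m\le n$, without integer points has width at most $\omega_n$ along some $w\in\Z^m\setminus\{0\}$.
\end{prop}

The same conclusion holds for every nonempty rational polyhedron $G\subseteq\R^m$ without integer points. If $G$ is bounded, apply the proposition to a small neighborhood of $G$. Otherwise let $V$ be the span of the recession cone of $G$. The set $G+V$ has no integer point, since adding a suitable integer vector of that cone would move such a point into $G$. So $V\ne\R^m$, and projecting $G$ and $\Z^m$ along $V$ reduces to the bounded case.

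\smallskip
Suppose that $A$ is integral and has rank $n$. A \emph{circuit} of $A$ is a nonzero vector $g$ in the kernel of $n-1$ linearly independent rows. By Cramer's rule we can scale $g$ so that it is integral and each entry of $Ag$ is zero or, up to sign, an $n\times n$ minor of $A$. We always use this scaling.

\begin{prop}[Sign-compatible decomposition, see {\cite[Proposition 1]{DKS}}]\label{prop:circuits}
Every $z\in\R^n$ can be written as $z=\sum_l\alpha_lg_l$ with at most $n$ circuits $g_l$ and coefficients $\alpha_l\ge0$, so that each nonzero entry of each $Ag_l$ has the same sign as the corresponding entry of $Az$.
\end{prop}

We also need a standard bound on facet normals.

\begin{lem}\label{lem:normals}
Let $\emptyset\ne S\subseteq\{0,\dots,k\}^n$. Each of the polyhedra $\conv(S)+\R^n_{\ge0}$ and $\conv(S)$ is described by inequalities whose normals are integer vectors $c$ with $\|c\|_\infty\le(nk)^n$.
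\end{lem}

\begin{proof}
The first polyhedron is full-dimensional. Each facet is parallel to $n-1$ linearly independent vectors that are unit vectors or differences of points of $S$. Cramer's rule gives an integer normal with entries at most $(n-1)!\,k^{n-1}$ in absolute value. The same applies to $\conv(S)+O$ for each of the $2^n$ orthants $O$. The intersection of these sets is $\conv(S)$, because every inequality valid for $\conv(S)$ is valid for one of them.
\end{proof}

\section{Polyhedra without Integer Points}

\subsection{The augmentation step}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Assume that no $y\in Q$ satisfies (a). For $d\in\{c,c\pm w_1,\dots,c\pm w_j\}$ the maximum of $d^\T y$ over $Q$ then exists and is less than $d^\T x+\frac12$. Let $m(d)$ be this maximum rounded down. Since $x\in Q'$,
\begin{equation}\label{eq:half}
0\le m(d)-d^\T x<\tfrac12 .
\end{equation}
Hence the integer $m(c+w_i)+m(c-w_i)-2m(c)$ lies strictly between $-1$ and $1$, so it is zero. Thus $m(c\pm w_i)=m(c)\pm z_i$ for an integer $z_i$. The cuts with normals $c\pm w_i$ now give
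\begin{equation}\label{eq:wedge}
c^\T y+|w_i^\T y-z_i|\le m(c)\qquad\text{for all }y\in Q'\text{ and all }i.
\end{equation}
If the maximum of $c^\T y$ over $Q'$ were less than $m(c)$, then $x\in Q^{(2)}$ would imply $c^\T x\le m(c)-1$, contrary to~\eqref{eq:half}. So some $y\in Q'$ has $c^\T y=m(c)\ge c^\T x$. By~\eqref{eq:wedge} it satisfies $w_i^\T y=z_i$ for all $i$, which is (b).
\end{proof}

\subsection{Building an orthant}

For the rest of this section, $P\subseteq\R^n$ is a rational polyhedron without integer points. We let $\omega$ be either $\omega_n$, or any number $\omega\ge1$ with $P\subseteq[0,\omega]^n$.

\begin{defn}
A \emph{frame} of size $j\ge0$ consists of vectors $w_1,\dots,w_j\in\Z^n$ and affine functions $p_1,\dots,p_j$ on $\R^n$, with gradients $u_1,\dots,u_j$, such that
\begin{enumerate}[(i)]
\item each $p_i$ is nonnegative on $P$;
\item the matrix $W$ with rows $w_1^\T,\dots,w_j^\T$ maps $\Z^n$ onto $\Z^j$;
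\item $w_i=u_i+\sum_{l<i}\eta_{il}u_l$ for reals $\eta_{il}$ with $|\eta_{il}|\le\frac12$.
\end{enumerate}
\end{defn}

Condition (i) says that $(p_1,\dots,p_j)$ maps $P$ into an orthant. Condition (iii) lets us round in these coordinates, by the nearest plane method~\cite{Babai}.

\begin{lem}\label{lem:round}
For every $v$ in the span of $u_1,\dots,u_j$, some integer combination of $w_1,\dots,w_j$ equals $v+\sum_i\eta_iu_i$ with all $|\eta_i|\le\frac12$.
\end{lem}

\begin{proof}
Expand $v$ in the vectors $u_i$. For $i=j,j-1,\dots,1$, subtract an integer multiple of $w_i$ that brings the coefficient of $u_i$ into $[-\frac12,\frac12]$. By (iii), this leaves the coefficients of $u_{i+1},\dots,u_j$ unchanged. The sum of the subtracted vectors is as required.
\end{proof}

\begin{lem}\label{lem:extend}
Consider a frame of size $j<n$ and a point $x\in P$ with $Wx\in\Z^j$. The frame can be extended to size $j+1$ in such a way that $p_{j+1}(x)\le\omega$.
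\end{lem}

\begin{proof}
Let $H=\{y:Wy=Wx\}$ and $\Lambda=\Z^n\cap\ker W$. By (ii), $H$ contains an integer point, so $H\cap\Z^n$ is a translate of $\Lambda$, a lattice of rank $n-j\ge1$. The rational polyhedron $G=P\cap H$ contains $x$ and misses this translate. Hence $G$ has width at most $\omega$ along some nonzero linear function $f$ on $\ker W$ that is integral on $\Lambda$. For $\omega=\omega_n$ this is Proposition~\ref{prop:flat}. For $P\subseteq[0,\omega]^n$, take a coordinate function that is not identically zero on $\Lambda$.

After dividing $f$ by a positive integer we have $f(\Lambda)=\Z$. Since $\Z^n/\Lambda\cong\Z^j$ is free, $\Lambda$ is a direct summand of $\Z^n$. So $f$ is the restriction of $y\mapsto w^\T y$ for some $w\in\Z^n$. Appending the row $w^\T$ to $W$ gives a map of $\Z^n$ onto $\Z^{j+1}$.

Let $\beta=\min\{w^\T y:y\in P,\ Wy=Wx\}$, so that $w^\T x-\beta\le\omega$. By linear programming duality there is $\pi\in\R^j$ such that
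\[
p_{j+1}(y):=w^\T y-\beta-\pi^\T(Wy-Wx)
\]
is nonnegative on all of $P$. Clearly $p_{j+1}(x)\le\omega$. Its gradient satisfies $w=u_{j+1}+W^\T\pi$, and $W^\T\pi$ lies in the span of $u_1,\dots,u_j$. Let $c$ be the integer combination given by Lemma~\ref{lem:round} for $v=W^\T\pi$, and put $w_{j+1}=w-c$. This achieves (iii) and preserves (ii).
\end{proof}

\subsection{Counting the augmentations}

The $1$-norm $\sum_ip_i$ is linear on $P$, but its gradient must be rounded before Lemma~\ref{lem:step} applies. We add enough concavity to absorb the rounding error. Put
\[
K=36n\omega,\qquad L=\ln(8n),
\]
and define $\psi$ on $[0,\infty)$ by $\psi(0)=0$ and
\[
\psi'(p)=K\big(2L-\min\{L,\ \ln(1+p/\omega)\}\big).
\]
Then $\psi$ is concave, $\psi''(p)=-K/(p+\omega)$ for $0<p<(8n-1)\omega$, and
\begin{equation}\label{eq:linear}
KL\,p\le\psi(p)\le2KL\,p\qquad\text{for all }p\ge0 .
\end{equation}
The \emph{potential} of $x\in P$ in a given frame is $\Phi(x)=\sum_{i=1}^j\psi(p_i(x))\ge0$.

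\begin{lem}\label{lem:psi}
If $0\le p\le3n\omega$ and $q\ge0$, then
\[
\psi(q)-\psi(p)\le\psi'(p)(q-p)-\tfrac32|q-p|+\frac{9(p+\omega)}{4K}.
\]
\end{lem}

\begin{proof}
Let $r=p+\omega$. Then $p+r\le(6n+1)\omega\le(8n-1)\omega$, so $\psi''\le-K/(2r)$ on $(0,p+r)$. As $\psi'$ is nonincreasing,
\[
|\psi'(\xi)-\psi'(p)|\ge\frac K{2r}\min\{|\xi-p|,r\}\qquad\text{for all }\xi\ge0 .
\]
The number $D=\psi(p)+\psi'(p)(q-p)-\psi(q)$ is the integral of the left-hand side over the interval between $p$ and $q$. Since $K\ge3$,
\[
\tfrac32|q-p|-D\le\int_0^\infty\max\Big\{0,\ \tfrac32-\frac K{2r}\min\{h,r\}\Big\}\,dh=\frac{9r}{4K}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:progress}
Fix a frame. Let $t\ge2$ and $x\in P^{(t)}$ with $\Phi(x)\le3nKL\omega$. There is $y\in P^{(t-2)}$ such that
\begin{enumerate}[(a)]
\item $\Phi(y)\le\Phi(x)-\frac14$, or
\item $\Phi(y)\le\Phi(x)+\frac14$ and $Wy$ is integral.
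\end{enumerate}
\end{lem}

\begin{proof}
By~\eqref{eq:linear} we have $\sum_ip_i(x)\le3n\omega$, and therefore
\[
\sum_{i=1}^j\frac{9(p_i(x)+\omega)}{4K}\le\frac{9n\omega}K=\frac14 .
\]
Let $v=-\sum_i\psi'(p_i(x))\,u_i$, and let $c\in\Z^n$ be its rounding from Lemma~\ref{lem:round}. By condition (iii), each $d\in\{c,c\pm w_1,\dots,c\pm w_j\}$ has the form $v+\sum_i\eta_iu_i$ with all $|\eta_i|\le\frac32$. For any $y\in P$, apply Lemma~\ref{lem:psi} with $p=p_i(x)$ and $q=p_i(y)$, and sum over $i$. This gives, for each such $d$,
\[
\Phi(y)-\Phi(x)\le-v^\T(y-x)-\tfrac32\sum_{i=1}^j|u_i^\T(y-x)|+\tfrac14\le-d^\T(y-x)+\tfrac14 .
\]
Now take $y$ from Lemma~\ref{lem:step} with $Q=P^{(t-2)}$. Its two cases yield the two cases claimed.
\end{proof}

Theorem~\ref{thm:empty} is the case $\omega=\omega_n$ of the following explicit statement.

\begin{thm}\label{thm:explicit}
Let $P\subseteq\R^n$ be a rational polyhedron without integer points. Let $\omega=\omega_n$, or let $\omega\ge1$ satisfy $P\subseteq[0,\omega]^n$. Then $P$ has Chv\'atal rank at most $900\,n^2\omega^2\ln(8n)$.
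\end{thm}

\begin{proof}
Put $N=\lfloor12nKL\omega\rfloor+n$. Then $2N\le864n^2\omega^2L+2n\le900n^2\omega^2L$. Suppose that $P^{(2N)}$ contains a point $x$. Start with the empty frame, whose potential is zero, and extend it at $x$ by Lemma~\ref{lem:extend}. Then perform the following iteration $N$ times:
\begin{quote}
Replace $x$ by the point $y$ of Lemma~\ref{lem:progress}. If case (b) holds, extend the frame at the new point by Lemma~\ref{lem:extend}.
\end{quote}
We check that every iteration can be carried out. After $i$ iterations, $x\in P^{(2N-2i)}$. Case (b) cannot occur with a frame of size $n$, since then $W$ is unimodular and $y$ would be an integer point of $P$. So Lemma~\ref{lem:extend} always applies, there are at most $n$ extensions, and case (b) occurs at most $n-1$ times.

By~\eqref{eq:linear}, an extension raises the potential of the current point by at most $2KL\omega$. A move in case (b) raises it by at most $\frac14$. All increases together therefore amount to at most
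\[
n\big(2KL\omega+\tfrac14\big)\le3nKL\omega .
\]
In particular, the hypothesis of Lemma~\ref{lem:progress} holds throughout.

Every other iteration lowers the potential by at least $\frac14$, and the potential is never negative. So there are at most $\lfloor12nKL\omega\rfloor$ such iterations. In total there are at most $N-1$ iterations, a contradiction. Hence $P^{(2N)}=\emptyset$.
\end{proof}

\section{Approximation of Objective Functions}

\subsection{A chain of approximations with small total error}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Let $J=\lfloor\log_3\|c\|_\infty\rfloor+2$. For $1\le j\le J$ choose
\[
\lambda_j\in I_j:=\big[\tfrac12\,3^{-j},\ \tfrac32\,3^{-j}\big]\qquad\text{and}\qquad c_j\in\Z^n
\]
so that $\delta_j:=\|\lambda_jc-c_j\|_\infty$ is as small as possible. We take $c_j$ to be a coordinatewise nearest integer vector to $\lambda_jc$. Thus $\delta_j\le\frac12$, and $c_j\ge0$ if $c\ge0$. Moreover $c_J=0$, because $\lambda_J\|c\|_\infty<\frac12$.

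\begin{claim}
For every integer $M\ge2$, at most $n\log_2M$ indices $j$ have $\delta_j\ge1/M$.
\end{claim}

\begin{proof}
Let $X$ be the set of these indices, and suppose that $2^{|X|}>M^n$. For $Y\subseteq X$ put $\lambda_Y=\sum_{j\in Y}3^{-j}$. Divide $[0,1)^n$ into $M^n$ half-open cubes of side $1/M$. There are distinct $Y,Z\subseteq X$ such that $\lambda_Yc$ and $\lambda_Zc$ fall, modulo $\Z^n$, into the same cube. For $\lambda=|\lambda_Y-\lambda_Z|$, the vector $\lambda c$ is then at $\infty$-distance less than $1/M$ from $\Z^n$. Let $j\in X$ be the least index lying in exactly one of $Y$ and $Z$. Since $\sum_{i>j}3^{-i}=\frac123^{-j}$, we have $\lambda\in I_j$. Hence $\delta_j<1/M$, a contradiction.
\end{proof}

For $0<\delta\le\frac12$, apply the claim with $M=\lceil1/\delta\rceil\le3/(2\delta)$. We obtain
\[
\sum_{j=1}^J\delta_j=\int_0^{1/2}\big|\{j:\delta_j\ge\delta\}\big|\,d\delta\le n\int_0^{1/2}\log_2\frac3{2\delta}\,d\delta=\frac{1+\ln3}{2\ln2}\,n\le1.6\,n .
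\]
Put $\lambda_0=1$, $\delta_0=0$ and $\mu_j=\lambda_{j-1}/\lambda_j\le9$. Then
\[
e_j=(c_{j-1}-\lambda_{j-1}c)-\mu_j(c_j-\lambda_jc),
\]
so $\|e_j\|_1\le n(\delta_{j-1}+9\delta_j)$. Summing over $j$ gives at most $16n^2$.
\end{proof}

\subsection{Polyhedra with integer points}\label{sec:general}

The classical link between faces without integer points and integrality gaps is the following (compare~\cite{CCH,BEHS}). We include the short proof.

\begin{lem}\label{lem:gap}
Let $Q$ be a rational polyhedron, and let the integer $\tau\ge0$ bound the rank of all rational polyhedra in $Q$ without integer points. Let $c\in\Z^n$, $\beta\in\Z$ and $\gamma\ge0$. If $c^\T x\le\beta$ holds on $Q_I$ and $c^\T x\le\beta+\gamma$ holds on $Q$, then $c^\T x\le\beta$ holds on $Q^{(t)}$ for $t=1+(\tau+1)\lfloor\gamma\rfloor$.
\end{lem}

\begin{proof}
One round gives $c^\T x\le\beta+\lfloor\gamma\rfloor$. Suppose that $c^\T x\le\beta+h$ holds on $Q^{(i)}$ for an integer $h\ge1$. The face of $Q^{(i)}$ where equality holds has no integer point, so by~\eqref{eq:face} it is disjoint from $Q^{(i+\tau)}$. The inequality is thus strict on the polyhedron $Q^{(i+\tau)}$, and $c^\T x\le\beta+h-1$ holds on $Q^{(i+\tau+1)}$.
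\end{proof}

The gap of a facet of $P_I$ can be exponentially large. We therefore apply Lemma~\ref{lem:gap} along the chain of Lemma~\ref{lem:chain}, once more inside an orthant.

\begin{lem}\label{lem:scaling}
Let $P\subseteq\R^n$ be a rational polyhedron with an integer point, and let the integer $\tau\ge0$ bound the rank of all rational polyhedra in $P$ without integer points. Let $s:\R^n\to\R^n$ be an affine map with integer coefficients that is nonnegative on $P$, and put $S=s(P\cap\Z^n)$. Suppose that $k$ is a positive integer such that every $\sigma\in S$ satisfies $\sigma\ge\sigma'$ for some $\sigma'\in S\cap[0,k]^n$. Then
\[
s(P^{(t)})\subseteq\conv(S)+\R^n_{\ge0}\qquad\text{for }t=19(\tau+1)kn^2 .
\]
\end{lem}

\begin{proof}
Call $a\in\Z^n_{\ge0}$ \emph{settled at time $i$} if $a^\T s(x)\ge\min_{\sigma\in S}a^\T\sigma$ for all $x\in P^{(i)}$. The polyhedron $\conv(S)+\R^n_{\ge0}$ is unchanged if $S$ is replaced by $S\cap[0,k]^n$. By Lemma~\ref{lem:normals}, it suffices to show that every nonzero $a\in\Z^n_{\ge0}$ with $\|a\|_\infty\le(nk)^n$ is settled at time $t$.

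Take $a_0=a,\dots,a_J=0$, with multipliers $\mu_j$ and errors $e_j$, from Lemma~\ref{lem:chain}. For $I\subseteq\{1,\dots,n\}$, the \emph{restriction} $a_j^I$ is obtained by setting the entries outside $I$ to zero. All restrictions of $a_J$ are settled at time $0$.

Assume that all restrictions of $a_j$ are settled at time $i$. Fix $I$ and $x\in P^{(i)}$, and let $R=\{l\in I:s_l(x)\le k\}$. Since $a_j^R$ is settled, some $\sigma\in S\cap[0,k]^n$ has $(a_j^R)^\T(\sigma-s(x))\le0$. The entries of $\sigma-s(x)$ are negative on $I\setminus R$, and at most $k$ in absolute value on $R$. Hence
\begin{align*}
(a_{j-1}^I)^\T(\sigma-s(x))&\le(a_{j-1}^R)^\T(\sigma-s(x))\\
&=\mu_j(a_j^R)^\T(\sigma-s(x))+(e_j^R)^\T(\sigma-s(x))\le k\|e_j\|_1 .
\end{align*}
So the inequality that settles $a_{j-1}^I$ is violated by at most $k\|e_j\|_1$ on $P^{(i)}$. As an inequality in $x$, it has integer coefficients and is valid for $P_I$. By Lemma~\ref{lem:gap}, every restriction of $a_{j-1}$ is settled at time $i+1+(\tau+1)\lfloor k\|e_j\|_1\rfloor$.

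Summing over $j$, the vector $a$ is settled at time $J+16(\tau+1)kn^2$. Finally, $J\le n\log_3(nk)+2\le3kn^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Theorem~\ref{thm:explicit} we may assume that $P$ has an integer point. Let $c\in\R^n$ have a finite maximum over $P_I$. In both parts we exhibit a map $s$ as in Lemma~\ref{lem:scaling} and a real vector $a\ge0$ such that $c^\T x+a^\T s(x)$ is constant. That lemma then shows that $c$ has the same maximum over $P^{(t)}$ as over $P_I$. As $t$ does not depend on $c$, it follows that $P^{(t)}=P_I$.

\smallskip
(i) We first reduce to $r=n$. A unimodular change of variables turns $A$ into $(\tilde A\ \ 0)$, where $\tilde A$ has $r$ columns. It preserves the greatest common divisor of the $r\times r$ minors in any $r$ rows, so the $r\times r$ minors of $\tilde A$ are bounded by $\Delta$. Neither this change nor the removal of the $n-r$ free variables affects the Chv\'atal rank.

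Now $c$ attains its maximum over $P$ at a vertex $v$. There are $n$ linearly independent rows of $A$ that are tight at $v$ and have $c$ in their conic hull. Let $s(x)$ be the vector of slacks of these rows, and let $a\ge0$ hold the coefficients of $c$.

Given $y\in P\cap\Z^n$, write $y-v=\sum_l\alpha_lg_l$ as in Proposition~\ref{prop:circuits}. Following~\cite{CGST}, consider the integer point
\[
y'=y-\sum_l\lfloor\alpha_l\rfloor g_l=v+\sum_l(\alpha_l-\lfloor\alpha_l\rfloor)g_l .
\]
By sign-compatibility, each entry of $Ay'$ lies between the corresponding entries of $Av$ and $Ay$. Thus $y'\in P$, and $s(y')\le s(y)$ because $s(v)=0$. Since $\|Ag_l\|_\infty\le\Delta$, we also have $s(y')\in[0,n\Delta]^n$. So Lemma~\ref{lem:scaling} applies with $k=n\Delta$, and with $\tau=O(n^4\log^7n)$ by Theorem~\ref{thm:empty}. This gives $t=O(\Delta n^7\log^7n)$.

\smallskip
(ii) Put $s_l(x)=k-x_l$ if $c_l\ge0$, and $s_l(x)=x_l$ otherwise. Let $a$ have entries $|c_l|$. Then $s(P)\subseteq[0,k]^n$, so Lemma~\ref{lem:scaling} applies. By Theorem~\ref{thm:explicit} we may take $\tau=O(n^2\min\{k,\omega_n\}^2\log n)$, which gives both bounds.
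\end{proof}

\section{Consequences for the 0/1 Cube}

In Lemma~\ref{lem:gap}, each unit of the gap costs $\tau+1$ rounds. In the $0/1$ cube two rounds per unit suffice, provided that the smaller faces of the cube are kept one step ahead. We recall the result to be proved.

\newtheorem*{thmcube}{Theorem~\ref{thm:cube}}
\begin{thmcube}
Every rational polytope in $[0,1]^n$ has Chv\'atal rank at most $32n^2+O(n\log n)$.
\end{thmcube}

\begin{proof}
Let $P$ be the polytope, and fix $c\in\Z^n\setminus\{0\}$ with $\|c\|_\infty\le n^n$. Take $c_j$, $\mu_j$ and $e_j$ from Lemma~\ref{lem:chain}, and put $\gamma_j=\lceil\|e_j\|_1\rceil$. Form a list of pairs that begins with $(c_J,0)$ and continues, for $j=J,J-1,\dots,1$, with
\[
(c_{j-1},\gamma_j),\ (c_{j-1},\gamma_j-1),\ \dots,\ (c_{j-1},0).
\]
Number the pairs $0,1,\dots,N$. The last one is $(c,0)$, and $N=\sum_j(\gamma_j+1)\le16n^2+2J$.

Let $F$ be a face of the cube. We say that a pair $(a,\gamma)$ \emph{holds on $F$ at time $t$} if for every $x\in P^{(t)}\cap F$ there is an integer point $y\in P\cap F$ with $a^\T(x-y)\le\gamma$. It then holds at all later times as well.

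\begin{claim}
Pair number $h$ holds on every $i$-dimensional face $F$ of the cube at time $2(h+i)$.
\end{claim}

\begin{proof}
We use induction on $h+i$. If $i=0$, take $y=x$. Let $i\ge1$, $t=2(h+i-1)$ and $Q=P^{(t)}\cap F$. By~\eqref{eq:face} we have $Q^{(2)}=P^{(t+2)}\cap F$. By induction, pair $h$ holds on every facet of $F$ at time $t$. Note also that a polytope $G\subseteq F$ missing all facets of $F$ has $G'=\emptyset$, because some coordinate lies strictly between $0$ and $1$ on $G$.

If $P\cap F$ has no integer point, then $Q$ misses all facets of $F$. So $Q'=\emptyset$ and there is nothing to prove. Assume now that $P\cap F$ has an integer point. The case $h=0$ is trivial, since $c_J=0$. For $h\ge1$, pair $h-1$ holds on $F$ at time $t$, and there are two possibilities.

Suppose that pairs $h-1$ and $h$ are $(c_j,0)$ and $(c_{j-1},\gamma_j)$. For $x\in Q$ choose an integer point $y\in P\cap F$ with $c_j^\T(x-y)\le0$. Since $\|x-y\|_\infty\le1$,
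\[
c_{j-1}^\T(x-y)=\mu_jc_j^\T(x-y)+e_j^\T(x-y)\le\|e_j\|_1\le\gamma_j .
\]

Otherwise the two pairs have the form $(a,\gamma+1)$ and $(a,\gamma)$. Let $\beta$ be the maximum of $a^\T y$ over $P\cap F\cap\Z^n$. Then $a^\T x\le\beta+\gamma+1$ on $Q$, and $a^\T x\le\beta+\gamma$ at the points of $Q$ that lie in a facet of $F$. Hence the face $G=\{x\in Q:a^\T x=\beta+\gamma+1\}$ misses all facets of $F$, and $Q'\cap G=G'=\emptyset$ by~\eqref{eq:face}. So $a^\T x<\beta+\gamma+1$ on the polytope $Q'$, and $a^\T x\le\beta+\gamma$ on $Q^{(2)}$.
\end{proof}

Apply the claim to the last pair and the whole cube. Since $J\le n\log_3n+2$, we have
\[
2(N+n)\le t^*:=\lceil32n^2+4n\log_3n+2n+8\rceil .
\]
So for every $x\in P^{(t^*)}$ and every $c$ as above, some integer point $y\in P$ has $c^\T x\le c^\T y$. If $P$ has no integer point, this means that $P^{(t^*)}=\emptyset$. Otherwise Lemma~\ref{lem:normals} gives $P^{(t^*)}=P_I$.
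\end{proof}

Two remarks on the scope of these results are in order. First, Theorems~\ref{thm:empty}, \ref{thm:general}(ii) and~\ref{thm:cube} extend to compact convex sets. Such a set lies in a rational polytope with the same integer points, inside the same box, and taking closures preserves inclusion. Second, our bounds concern the depth of cutting-plane proofs and do not make their length polynomial. We also do not determine the exponent in Theorem~\ref{thm:empty}: the largest rank of a rational polyhedron in $\R^n$ without integer points now lies between $n$ and $O(n^4\log^7n)$.

\end{document}
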